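\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\begin{document}

\begin{center}
{\bfseries Roth's theorem with explicit constants for almost all radicals $\boldsymbol{\sqrt[n]{d}}$\\ and almost all cubic irrationals}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.5cm}

\textbf{\S 1. Introduction.}
\vspace{0.5cm}

Let $T(d)$ be the length of the period of the continued fraction for $\sqrt d$. The moment estimates of F.~Battistoni, L.~Greni\'e and G.~Molteni \cite{BGM} and of M.A.~Korolev \cite{Kor} show that very long periods are rare. The period ends with the partial quotient $2[\sqrt d\,]$, so the opposite problem is to show that a large partial quotient rarely comes early. After the work of C.~Hooley \cite{Hoo}, T.~Reuss \cite{Reu} and others, Y.~Diao \cite{Diao} proved that, for almost all $d$, the fundamental solution of Pell's equation exceeds any fixed power of $d$.

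The question about large partial quotients makes sense for $\sqrt[n]{d}$ with any $n$, and for any real algebraic irrational $\alpha$. In degree three and higher there is no period, and one has to control the whole infinite expansion. By the theorem of K.F.~Roth \cite{Roth}, the quantity
\[
c_{\varepsilon}(\alpha)=\inf_{p\in\Z,\ q\ge 1}\,q^{2+\varepsilon}\Bigl|\alpha-\frac pq\Bigr|
\]
is positive for every $\varepsilon>0$. Hence the partial quotients $a_j$ and the denominators $q_j$ of the convergents satisfy $a_{j+1}\le q_j^{\varepsilon}/c_\varepsilon(\alpha)$. However, Roth's proof gives no lower bound for $c_\varepsilon(\alpha)$.

For a general $\alpha$, the best effective exponent is only slightly less than the degree (N.I.~Feldman \cite{Fel}; see also \cite{CDT}). Effective exponents close to $2$ are known for special numbers, such as $\sqrt[n]{a/b}$ with $a/b$ extremely close to $1$ (see \cite{Bak,BM,Chu1}, and \cite{Bad} for cubic irrationals). P.~Vojta \cite{Voj} obtained a bound polynomial in the height of $\alpha$, but his $\alpha$ lies in a fixed number field and the polynomial is ineffective. The statistical problem was considered by F.~Adiceam and V.~Shirandami \cite{AS}, whose estimates concern fractions $p/q$ of small height compared with that of $\alpha$. As far as we know, no explicit lower bound for $c_\varepsilon(\alpha)$ with small $\varepsilon$ was available for a positive proportion of cube roots, or of cubic irrationals.

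Here we prove such bounds for almost all of these numbers. All constants below, including the implied ones, are effectively computable.
\vspace{0.3cm}

\textsc{Theorem 1.} \emph{For any $n\ge2$ and $0<\varepsilon\le1$ there are $A,c>0$ with the following property. For all positive integers $d\le x$, with $O(x^{1-c})$ exceptions,}
\[
\Bigl|\sqrt[n]{d}-\frac pq\Bigr|\ge\frac{1}{x^{A}q^{2+\varepsilon}}\qquad\textit{for all integers } p \textit{ and } q\ge1 .
\]

\textsc{Theorem 2.} \emph{For any $0<\varepsilon\le1$ there are $A,c>0$ with the following property. For all irreducible cubic polynomials with integer coefficients in $[-x,x]$, with $O(x^{4-c})$ exceptions, every real root $\alpha$ satisfies}
\[
\Bigl|\alpha-\frac pq\Bigr|\ge\frac{1}{x^{A}q^{2+\varepsilon}}\qquad\textit{for all integers } p \textit{ and } q\ge1 .
\]

For radicals we can remove the factor $x^{A}$ and find the true size of Roth's constant.
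\vspace{0.3cm}

\textsc{Theorem 3.} \emph{Let $n\ge2$, $0<\varepsilon\le1$, $Q_0\ge1$ and $x\ge16$. The number of $d\le x$ such that $|\sqrt[n]{d}-p/q|\le q^{-2-\varepsilon}$ for some irreducible fraction with $q\ge Q_0$ is}
\[
\ll_{n,\varepsilon}\ \frac{x}{Q_0^{\,\varepsilon}}+\frac{x\ln\ln x}{\ln x}.
\]

\textsc{Corollary 1.} \emph{Roth's constant of $\sqrt[n]{d}$ is distributed like that of a random real number: for every $y>0$,}
\[
\lim_{x\to\infty}\frac1x\,\#\bigl\{d\le x:\ c_\varepsilon(\sqrt[n]{d})<y\bigr\}=\mathrm{meas}\,\bigl\{\xi\in[0,1]:\ c_\varepsilon(\xi)<y\bigr\}\le 2y\,\frac{\zeta(1+\varepsilon)}{\zeta(2+\varepsilon)}.
\]
\emph{In particular, if $\omega(d)\to\infty$ arbitrarily slowly, then for almost all $d$ the continued fraction for $\sqrt[n]{d}$ satisfies $a_{j+1}\le\omega(d)\,q_j^{\varepsilon}$ for every $j\ge0$.}
\vspace{0.3cm}

For example, more than $96\%$ of the integers $d$ satisfy $|\sqrt[3]{d}-p/q|\ge\frac1{100}\,q^{-5/2}$ for all fractions $p/q$.
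\vspace{0.3cm}

\textsc{Corollary 2.} \emph{For all irreducible integral binary cubic forms $F$ with coefficients in $[-x,x]$, with $O(x^{4-c})$ exceptions, one has $|F(p,q)|\gg x^{-A-4}q^{1-\varepsilon}$ for all integers $p$ and $q\ge1$.}
\vspace{0.3cm}

\textsc{Remark.} The exceptional sets are counted but not determined, so we do not obtain an effective form of Roth's theorem for a prescribed number. We do not treat general numbers of degree $n\ge4$. For $n=2$, Corollary 1 recovers the result on Pell's equation quoted above, which is proved in a sharper form in \cite{Diao}; the true order of $T(d)$ remains unknown.
\vspace{0.3cm}

The proof places $\alpha$ in a family $\alpha(t)$, $t=0,1,2,\dots$, which satisfies a Riccati equation in $t$. Moving an approximation $p/q$ along the corresponding linear system produces power series with rational coefficients and small denominators. With their help we show that only boundedly many $\alpha(t)$ have exceptional approximations of the same order of magnitude (\S 4), and that, for generic parameters, only boundedly many have them at widely separated orders (\S 5).

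The argument of \S 4 uses Thue's Wronskian, in the manner familiar from function fields \cite{Sch}; auxiliary curves of degree one in $p/q$ are also the main tool of \cite{Diao}. The argument of \S 5 combines Roth's method with graded Pad\'e approximations, an idea of G.V.~Chudnovsky \cite{Chu2}, and with the product theorem of G.~Faltings \cite{Fal}.
\vspace{0.5cm}

\textbf{\S 2. Auxiliary assertions.}
\vspace{0.5cm}

We write $\|P\|$ for the sum of the absolute values of the coefficients of a polynomial $P$, and $\hgt$ for the absolute logarithmic Weil height.
\vspace{0.3cm}

\textsc{Lemma 1.} \emph{A system of $M$ homogeneous linear equations in $M'\ge2M$ unknowns, with integer coefficients of absolute value at most $B\ge1$, has a non-zero integer solution bounded by $M'B$.}
\vspace{0.3cm}

This is Siegel's lemma \cite[\S 2.9]{BG}. Given positive integers $r_1,\dots,r_m$ and a tuple $I=(i_1,\dots,i_m)$ of integers with $0\le i_j\le r_j$, put $|I|_r=i_1/r_1+\dots+i_m/r_m$.
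\vspace{0.3cm}

\textsc{Lemma 2.} \emph{For $\gamma>0$, the number of tuples $I$ with $|I|_r\le m(\frac12-\gamma)$ is at most $e^{-2\gamma^2m}\prod_j(r_j+1)$.}
\vspace{0.3cm}

This is a special case of Hoeffding's inequality \cite{Hoe}.

Let $G$ be a non-zero form on $\mathbb P^{n_0}\times\dots\times\mathbb P^{n_m}$ of multidegree $(d_0,\dots,d_m)$. Expand it in affine coordinates centred at a given point. The \emph{index} of $G$ at this point is the least value of $\sum_j k_j/d_j$ over the monomials that occur, where $k_j$ is the degree of the monomial in the $j$-th group of coordinates.
\vspace{0.3cm}

\textsc{Lemma 3.} \emph{Given $m\ge1$, $n_0,\dots,n_m\ge1$ and $0<\Theta<1$, there is an effective $B$ with the following property. Suppose that $G$ has integer coefficients, that $d_j\ge Bd_{j+1}$ for $0\le j<m$, and that the index of $G$ at an algebraic point $(Y_0,\dots,Y_m)$ is at least $\Theta$. Then, for some $j$, the point $Y_j$ is a zero of a non-zero integral form $R$ on $\mathbb P^{n_j}$ with}
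\[
\deg R\le B,\qquad \ln\|R\|\le B\,\frac{d_0+\ln\|G\|}{d_j}.
\]

This is the product theorem \cite[\S 3]{Fal}, in the explicit version of J.-H.~Evertse \cite[Corollary]{Eve}. There the point is shown to lie on a product of subvarieties $Z_j\subset\mathbb P^{n_j}$, at least one of them proper. The degrees of the $Z_j$ and of their fields of definition are bounded, and the height of $Z_j$ is $\ll(d_0+\ln\|G\|)/d_j$. To get $R$, take the Chow form of the union of the conjugates of a proper $Z_j$, and substitute the hyperplanes $S_1Y,S_2Y,\dots$, where the $S_i$ are bounded skew-symmetric integer matrices chosen so that the result is not identically zero in $Y$.
\vspace{0.5cm}

\textbf{\S 3. Initial transformations.}
\vspace{0.5cm}

Fix $n\ge2$ and $0<\delta\le1$. We treat two families of polynomials together:
\[
\text{(R)}\quad f(X)=X^n-v;\qquad\qquad\text{(C)}\quad f(X)=X^3+uX-v\quad(n=3).
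\]
In case (R) we put $u=0$, and the variable $u$ and its increments are to be omitted everywhere. Let $\Delta(u,v)$ be the discriminant of $f$.

The letter $C$ denotes constants that depend \emph{only on $n$} and may change from line to line. All other constants may depend on $n$ and $\delta$. The parameter $H$ is sufficiently large in terms of $n$ and $\delta$, and $h=\ln H$.

A triple of integers $\tau=(u,v,z)$ is called \emph{admissible} if $|u|,|v|\le H^7$, $1\le z\le H^7$, if $v>0$ in case (R) and $u\ne0$ in case (C), and if $\Delta$ has no zeros in the complex polydisc
\[
\mathcal D=\{(u',v'):\ |u'-u|\le1,\ |v'-v|\le2Hz\}.
\]
The roots $X_1,\dots,X_n$ of $f$ are then holomorphic in $\mathcal D$ and bounded there by $H^C$. We take for $X_1$ a root that is real at $(u,v)$, the positive one in case (R), and put
\[
\alpha(t)=X_1(u,v+tz),\qquad |t|\le2H.
\]
This function is real for real $t$.

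Define a matrix $\Phi=\Phi(u,v)$, in cases (R) and (C) respectively, by
\[
\Phi=\begin{pmatrix}X_1&0\\1&1\end{pmatrix},\qquad
\Phi=\begin{pmatrix}(X_3-X_2)X_1&(X_1-X_3)X_2\\X_3-X_2&X_1-X_3\end{pmatrix}.
\]
Its first column is proportional to $(X_1,1)^{\top}$. Its determinant is $X_1$ in case (R) and $\pm\sqrt\Delta$ in case (C).

A permutation of the roots replaces $\Phi$ by $\Phi g$, where $g$ is a \emph{constant} invertible matrix. In case (R) this is clear. In case (C), denote the columns by $e_1,e_2$ and put $e_3=(X_2-X_1)(X_3,1)^{\top}$. Then $e_1+e_2+e_3=0$, and a permutation $\pi$ sends $e_j$ to $\mathrm{sgn}(\pi)e_{\pi(j)}$. So in this case the matrices $g$ form the irreducible two-dimensional representation of $S_3$.

It follows that $\Delta^2(\partial\Phi/\partial v)\Phi^{-1}$ is a fixed matrix of polynomials in $u,v$. Indeed, $\partial X_j/\partial v=1/f'(X_j)$, so its entries are symmetric polynomials in the roots.

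For an integer $0\le t\le H$ put $\Delta_t=\Delta(u,v+tz)$, so that $1\le|\Delta_t|\le H^C$, and
\[
U_t(w_1,w_2)=\Phi(u+w_1,v+tz+w_2)\,\Phi(u,v+tz)^{-1}.
\]

\textsc{Lemma 4.} (a) \emph{The Taylor series of $U_t(\Delta_t^3w_1,\Delta_t^3w_2)$ has coefficients in $M_2(\Z)$.}

(b) \emph{Let $\theta=1$ in case} (C), \emph{and let $\theta>0$ be arbitrary in case} (R). \emph{Suppose that $(u+w_1,v+tz+w_2)\in\mathcal D$, and let $X$ be the value of $X_1$ at this point. If $p,q\in\mathbb C$ and $(\xi,\eta)^{\top}=U_t(w_1,w_2)(p,q)^{\top}$, then}
\[
|\xi-\theta X\eta|\le H^C|p-\theta\alpha(t)q|,\qquad |\eta|\le H^C\bigl(|q|+|p-\theta\alpha(t)q|\bigr).
\]

\textsc{Proof.} (a) Let $\rho$ be a root of $f$ at the point $(u,v+tz)$, and let $\lambda=f'(\rho)$. This is an algebraic integer dividing $\Delta_t$. The substitution $X=\rho+\lambda\chi$, $w_i=\lambda^2w_i'$ turns the equation for the root at the shifted point into
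\begin{equation}\label{hensel}
\chi+\sum_{j=2}^n\binom nj\rho^{n-j}\lambda^{j-2}\chi^j+w_1'(\rho+\lambda\chi)=w_2'.
\end{equation}
Hence $\chi$ is a power series in $w_1',w_2'$ whose coefficients are algebraic integers. Also, the entries of $\Delta_t\Phi(u,v+tz)^{-1}$ are algebraic integers, and $U_t(0,0)$ is the identity matrix. So the coefficients in question are algebraic integers. An automorphism of $\overline\Q$ permutes the Taylor series of the roots. It therefore multiplies both matrices $\Phi$ in the definition of $U_t$ on the right by the same $g$, and leaves $U_t$ unchanged. Thus the coefficients are rational.

(b) In case (R) we have $U_t=\diag(X/\alpha(t),1)$ and $\alpha(t)\ge1$. In case (C) the entries of $U_t$ are bounded by $H^C$, since $|\Delta_t|\ge1$, and $U_t$ sends $(\alpha(t),1)^{\top}$ to a multiple of $(X,1)^{\top}$. It remains to write $(p,q)=q(\alpha(t),1)+(p-\alpha(t)q)(1,0)$. $\square$
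\vspace{0.5cm}

\textbf{\S 4. Approximations of the same order of magnitude.}
\vspace{0.5cm}

\textsc{Lemma 5.} \emph{There are positive constants $A_1,c_1$ with the following property. Let $\tau$ be admissible and $Q\ge H^{A_1}$. Let $\theta=1$ in case} (C), \emph{and let $1\le\theta\le Q^5$ in case} (R). \emph{Then there are only $O(1)$ integers $0\le t\le H^{c_1}$ for which the system}
\begin{equation}\label{same}
1\le q\le Q,\qquad |q\,\theta\alpha(t)-p|\le Q^{-1-\delta}
\end{equation}
\emph{is solvable in integers.}
\vspace{0.3cm}

\textsc{Proof.} Put $L=\ln Q$, $N=H^{c_1}$ and $\beta(t)=\theta\alpha(t)=\sum_l b_lt^l$. The $b_l$ are real, and $|b_l|\le Q^6H^{-l}$ by Cauchy's inequality. Let
\[
k=\lceil24L/h\rceil,\qquad k_1=\lceil12k/\delta\rceil,\qquad E=k+k_1\ll L/h .
\]
We take $c_1\le1/4$ so small that $(2N)^E\le Q^{\delta/16}$.

Note that $k_1(1+5\delta/8)\ge E(1+\delta/2)$. By Minkowski's theorem on linear forms, there is a non-zero $S\in\Z[t]$ of degree less than $k_1$, with coefficients bounded by $Q^{1+5\delta/8}$, such that each of the first $E$ Taylor coefficients of $S\beta$ is within $Q^{-1-\delta/2}$ of an integer. Let $P\in\Z[t]$, $\deg P<E$, have these integers as its coefficients. The remaining terms of $S\beta$ involve only the $b_l$ with $l>k$. For $|t|\le2N$ they contribute at most $Q^2\cdot Q^6(2N/H)^k\le Q^{-4}$. Hence
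\begin{equation}\label{PS}
|S(t)|\le Q^{1+11\delta/16},\qquad |S(t)\beta(t)-P(t)|\le2Q^{-1-7\delta/16}\qquad(|t|\le2N).
\end{equation}

Let $t_0\in[0,N]$ be an integer for which (\ref{same}) has a solution $p,q$. Put
\[
V(w)=(\xi(w),\eta(w))^{\top}=U_{t_0}(0,zw)(p,q)^{\top},\qquad W(w)=P(t_0+w)\eta(w)-S(t_0+w)\xi(w).
\]
We have $W=-(S\beta-P)\eta-S(\xi-\beta\eta)$. If $A_1$ is large, then (\ref{PS}) and Lemma 4(b) give, for $|w|\le1$,
\[
|W(w)|\le H^C\bigl(Q^{-7\delta/16}+Q^{-5\delta/16}\bigr)\le Q^{-\delta/4}.
\]
So every Taylor coefficient of $W$ is at most $Q^{-\delta/4}$ in absolute value. By Lemma 4(a), the coefficient of $w^j$ lies in $\Delta_{t_0}^{-3j}\Z$, and therefore vanishes if $H^{Cj}<Q^{\delta/4}$. Thus $W(w)=O(w^s)$ at $w=0$, where $s$ does not depend on $t_0$ and $s-1\gg L/h$.

Now regard $\Phi=\Phi(u,v+tz)$ as a function of $t$, and put
\[
\mathcal A=\Phi'\Phi^{-1},\qquad \Pi=(P,S)^{\top},\qquad \Omega=\det(\Pi,\ \Pi'-\mathcal A\Pi).
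\]
By \S 3, $\Delta(u,v+tz)^2\,\Omega(t)$ is a polynomial of degree at most $2E+C$. Since $V(0)\ne0$ and $W=\det(\Pi,V)$, we have $\Pi(t_0+w)=\psi(w)V(w)+O(w^s)$ with a holomorphic function $\psi$. Since $V'=\mathcal AV$, this gives $\Pi'-\mathcal A\Pi=\psi'V+O(w^{s-1})$. So $\Omega$ vanishes at $t_0$ to order at least $s-1$. If $\Omega\not\equiv0$, the number of points $t_0$ is at most $(2E+C)/(s-1)\ll1$, as required.

Suppose that $\Omega\equiv0$. The Wronskian of the two coordinates of $\Phi^{-1}\Pi$ equals $\Omega/\det\Phi$, so this vector has a constant direction.

In case (R) this means that $P/S$ is a constant multiple of $(v+tz)^{1/n}$, whence $P=0$. But $|\beta|\ge1$ on the circle $|t|=1$, and $|S|\ge1$ at some point of this circle. This contradicts (\ref{PS}).

In case (C) the polynomial $f$ is irreducible over $\mathbb C(t)$, and its discriminant $-4u^3-27(v+tz)^2$ is not a square, because $u\ne0$. So analytic continuation in $t$ realizes all permutations of the roots, while it leaves $\Pi$ unchanged. The constant direction is then invariant under all the matrices $g$ of \S 3. This contradicts the irreducibility of the representation. $\square$
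\vspace{0.5cm}

\textbf{\S 5. Approximations of widely separated orders.}
\vspace{0.5cm}

Let $\nu$ be the number of coordinates of $\tau$, so that $\nu=2$ in case (R) and $\nu=3$ in case (C).
\vspace{0.3cm}

\textsc{Lemma 6.} \emph{There are positive constants $m,A_2,c_2,B_2$ with the following property. Let $\tau$ be admissible and $2\le N\le H^{c_2}$. Suppose that integers $t_1,\dots,t_m\in[0,N]$ and irreducible fractions $p_j/q_j$ satisfy}
\[
|q_j\alpha(t_j)-p_j|\le q_j^{-1-\delta},\qquad q_1\ge H^{A_2},\qquad q_{j+1}\ge q_j^{A_2}.
\]
\emph{Then $\tau$ is a zero of a non-zero integral polynomial $R$ in $\nu$ variables with $\deg R\le B_2$ and $\|R\|\le N^{B_2}$.}
\vspace{0.3cm}

\textsc{Proof.} Put $\gamma=\delta/16$. We shall choose, in this order, a small $\kappa\in(0,1/4)$, a large integer $m\ge40/\delta$, and then a large $A_2$ and a small $c_2\le\kappa$. Let $L_j=\ln q_j$, $\Lambda=L_m/\gamma$, and
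\[
r_j=\lceil\Lambda/L_j\rceil,\qquad r=r_1+\dots+r_m,\qquad J=\lceil6m\Lambda/h\rceil,\qquad K=\lceil\kappa J\rceil .
\]
Then $r\le4\Lambda/(A_2h)$, and for large $A_2$
\begin{equation}\label{par}
\Lambda\le r_jL_j\le(1+\gamma)\Lambda,\qquad r\le K\le J\le7m\Lambda/h,\qquad H^K\le e^{14\kappa m\Lambda}.
\end{equation}
We write $\tau'=(u',v',z')$ for a variable triple.
\vspace{0.2cm}

\emph{1. The auxiliary polynomial.} We look for a non-zero integral polynomial $P(\tau';T_1,\dots,T_m)$ of degree at most $K$ in each coordinate of $\tau'$ and at most $r_j$ in $T_j$. Let $P_I$ be its derivative of order $I$ in $T_1,\dots,T_m$, divided by $i_1!\cdots i_m!$. We require that, for $|I|_r\le m(\frac12-\gamma)$, for all $u',v'$ with $\Delta(u',v')\ne0$ and for every branch $X$ of the root,
\begin{equation}\label{pade}
P_I\bigl(\tau';X(u',v'+t_1z'),\dots,X(u',v'+t_mz')\bigr)=O(z'^{J})\qquad(z'\to0).
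\end{equation}

To count the conditions, take $u'$ and $\rho=X(u',v')$ as independent variables. Put
\[
v'=\rho^n+u'\rho,\qquad\lambda=n\rho^{n-1}+u',\qquad z'=\lambda^2\zeta .
\]
By (\ref{hensel}) with $w_1'=0$,
\[
X(u',v'+t_jz')=\rho+\lambda\sum_{l\ge1}\chi_l(u',\rho)\,t_j^l\zeta^l ,
\]
where the $\chi_l$ are fixed integral polynomials. Induction gives $\deg\chi_l\le Cl$, and the method of majorants gives $\|\chi_l\|\le C^l$.

Since $r\le K\le J$, the coefficient of $\zeta^l$, $l<J$, on the left of (\ref{pade}) is a polynomial in $u',\rho$ of degree at most $CJ$. Its coefficients are integral linear forms, with entries at most $N^{CJ}$, in the unknown coefficients of $P$. By Lemma 2, it suffices to satisfy at most
\[
(CJ)^{\nu}e^{-2\gamma^2m}\prod_j(r_j+1)
\]
equations. The number of unknowns lies between $(\kappa J)^\nu\prod_j(r_j+1)$ and $e^{4J}$. We choose $m$ so that $C^\nu e^{-2\gamma^2m}\le\kappa^\nu/2$. Lemma 1 then provides $P$ with
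\begin{equation}\label{height}
\|P\|\le N^{CJ}\le H^{CK}.
\end{equation}
The point of this construction is that $P$ does not depend on the triple $\tau$, except through its degrees and the $t_j$.
\vspace{0.2cm}

\emph{2. Vanishing.} Let $|u'-u|\le1$ and $|v'-v|\le1$. The left side of (\ref{pade}), with $X=X_1$, is holomorphic in the disc $|z'|\le Hz/N$, and for every $I$ it is bounded there by $H^{CK}$. If $|I|_r\le m(\frac12-\gamma)$ and $|z'|\le2z$, Schwarz's lemma improves this bound to
\begin{equation}\label{schwarz}
H^{CK}(2N/H)^J\le H^{CK}e^{-3m\Lambda}.
\end{equation}

Let $P^*(\tau';V_1,\dots,V_m)$ be the homogenization of $P$, of degree $r_j$ in the vector $V_j=(\xi_j,\eta_j)^{\top}$, where $T_j=\xi_j/\eta_j$. Put $\Phi_j(\tau')=\Phi(u',v'+t_jz')$. For $w\in\mathbb C^\nu$ and $s\in\mathbb C^m$ define
\[
W(w,s)=P^*(\tau+w;V_1,\dots,V_m),\qquad V_j=\Phi_j(\tau+w)\,\Phi_j(\tau)^{-1}(p_j+s_j,\,q_j)^{\top}.
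\]
The matrix in $V_j$ is $U_{t_j}(w_1,w_2+t_jw_3)$. By Lemma 4(a),
\begin{equation}\label{integral}
W(Dw,s)\in\Z[[w]][s],\qquad\text{where}\quad D=\prod_j\Delta_{t_j}^3,\quad|D|\le H^{Cm}.
\end{equation}

Suppose that $|w_i|\le1$ and $|s_j|\le q_j^{-1-\delta}$. Let $\alpha_j$ be the value of $X_1(u',v'+t_jz')$ at $\tau'=\tau+w$. By Taylor's formula,
\[
W(w,s)=\sum_IP_I(\tau+w;\alpha_1,\dots,\alpha_m)\prod_j(\xi_j-\alpha_j\eta_j)^{i_j}\eta_j^{r_j-i_j}.
\]
The sum has at most $2^r$ terms. By Lemma 4(b) and (\ref{par}), the product over $j$ does not exceed
\[
H^{Cr}\exp\bigl((1+\gamma)m\Lambda-(2+\delta)\Lambda|I|_r\bigr).
\]
For $|I|_r>m(\frac12-\gamma)$ the exponent is at most $(4\gamma-\delta/2)m\Lambda=-\delta m\Lambda/4$. For the other $I$ it is at most $2m\Lambda$, and we apply (\ref{schwarz}). Hence
\[
|W(w,s)|\le H^{CK}e^{-\delta m\Lambda/4}\le e^{-\delta m\Lambda/5}.
\]
The last step uses (\ref{par}) and fixes $\kappa$. This is legitimate, because $C$ depends only on $n$.

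By Cauchy's inequality, the coefficient of $w^ks^I$ in $W$ is at most $\exp(-\delta m\Lambda/5+4\Lambda|I|_r)$. For $|I|_r\le1$ this does not exceed $e^{-\delta m\Lambda/10}$. By (\ref{integral}), such a coefficient vanishes if $Cmh|k|<\delta m\Lambda/10$, where $|k|$ is the total degree of $w^k$. Since $K\ll\Lambda/h$, there is a constant $0<\sigma<1$ such that
\begin{equation}\label{vanish}
W\ \text{contains no monomial }w^ks^I\ \text{with}\ |k|\le\sigma K\ \text{and}\ |I|_r\le1 .
\end{equation}
Here and in the rest of the proof, the constants do not depend on $A_2$ or $c_2$.
\vspace{0.2cm}

\emph{3. Application of the product theorem.} For variable vectors $Y_1,\dots,Y_m\in\mathbb C^2$ put
\[
G(\tau';Y_1,\dots,Y_m)=\prod P^*\bigl(\tau';\Phi_1(\tau')Y_1,\dots,\Phi_m(\tau')Y_m\bigr).
\]
The product is taken over all $\mu=(n!)^m$ ways to order, independently for each $j$, the roots of $X^n+u'X-(v'+t_jz')$. By the theorem on symmetric functions, $G$ is an integral polynomial. It is non-zero, because $P\ne0$ and the matrices $\Phi_j(\tau')$ are invertible for generic $\tau'$. It is homogeneous of degree $d_j=\mu r_j$ in $Y_j$.

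The roots are $O(N(1+|\tau'|))$, and the entries of $\Phi_j$ have degree at most two in the roots. So the total degree of $G$ in $\tau'$ is at most $\mu(3K+2r)\le5\mu K$. Estimating $G$ on the unit polydisc by (\ref{height}), we also get $\ln\|G\|\ll J\ln N$.

Homogenize $G$ in $\tau'$ to degree $d_0=5\mu K$, and consider the algebraic point
\[
Y_0^*=(1:\tau)\in\mathbb P^{\nu},\qquad Y_j^*=\Phi_j(\tau)^{-1}(p_j,q_j)^{\top}\in\mathbb P^1\quad(1\le j\le m).
\]
The formulas $\tau'=\tau+w$ and $Y_j=\Phi_j(\tau)^{-1}(p_j+s_j,q_j)^{\top}$ define affine coordinates centred at this point. In these coordinates one of the factors of $G$ is $W$, and the others are holomorphic at the origin. By (\ref{vanish}), the index of $G$ is at least $\Theta=\sigma/(5\mu)$. Moreover, $d_j/d_{j+1}\gg A_2$ for $0\le j<m$. So Lemma 3 applies if $A_2$ is large.

Suppose that it yields an index $j\ge1$. Then $Y_j^*$ is a root of an integral binary form $R$ of bounded degree, whence
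\[
\hgt(Y_j^*)\ll\frac{J\ln N}{r_j}\ll c_2L_j .
\]
On the other hand, the entries of $\Phi_j(\tau)$ are algebraic integers whose conjugates are bounded by $H^C$. As $p_j/q_j$ is irreducible, we get $L_j\le\hgt(p_j:q_j)\le\hgt(Y_j^*)+Ch$. Thus $L_j\ll(c_2+1/A_2)L_j$, which is impossible for small $c_2$ and large $A_2$.

Therefore $j=0$. Then $\tau$ is a zero of a non-zero integral polynomial $R$ of bounded degree with $\ln\|R\|\ll J\ln N/K\ll\ln N$. $\square$
\vspace{0.5cm}

\textbf{\S 6. Proofs of Theorems 1 and 2.}
\vspace{0.5cm}

We first combine the two preceding lemmas. We shall use the following remark: if $|q\xi-p|\le q^{-1-\delta}$ and $q\le Q\le q^{1+\delta/3}$, then
\begin{equation}\label{window}
|q\xi-p|\le Q^{-1-\delta/2}.
\end{equation}

\textsc{Lemma 7.} \emph{There are positive constants $A_3,c_3$ and a set $\mathcal E$ of at most $H^{1/2}$ non-zero polynomials of bounded degree in $\nu$ variables, with the following property. Let $\tau$ be admissible and not a zero of any polynomial in $\mathcal E$. Then there are only $O(1)$ integers $0\le t\le H^{c_3}$ such that $|\alpha(t)-p/q|\le q^{-2-\delta}$ for some irreducible fraction with $q\ge H^{A_3}$.}
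\vspace{0.3cm}

\textsc{Proof.} Take $A_1,c_1$ from Lemma 5, applied with $\delta/2$ in place of $\delta$. Let $A_3=\max(A_1,A_2)$, $c_3\le\min(c_1,c_2)$ and $N=H^{c_3}$. Let $\mathcal E$ consist of all non-zero integral $R$ with $\deg R\le B_2$ and $\|R\|\le N^{B_2}$. For small $c_3$ there are at most $H^{1/2}$ of them.

For each integer $t$ in question, choose one fraction and denote its denominator by $q(t)$. Any range $Q\le q\le Q^{A_2}$ with $Q\ge H^{A_3}$ is covered by $O(1)$ ranges to which (\ref{window}) applies. By Lemma 5, it contains $q(t)$ for only $O(1)$ values of $t$. So, if the total number of $t$ exceeds a suitable constant, we can select $t_1,\dots,t_m$ with $q(t_{j+1})\ge q(t_j)^{A_2}$. By Lemma 6, $\tau$ is then a zero of a polynomial in $\mathcal E$. $\square$
\vspace{0.3cm}

\textsc{Proof of Theorem 1.} We use case (R) with $\delta=\varepsilon$, $H=x^{1/4}$ and $N=H^{c_3}$. Let $\mathcal B$ be the set of $d\in[4H^2,x]$ such that $|\sqrt[n]{d}-p/q|\le q^{-2-\varepsilon}$ for some irreducible fraction with $q\ge H^{A_3}$.

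All pairs $(v,z)$ with $3H^2\le v\le x$ and $1\le z\le H$ are admissible. At most $O(xH^{1/2})$ of them are zeros of polynomials in $\mathcal E$. Every $d\in\mathcal B$ has $\gg HN$ representations $d=v+tz$ with such a pair and with $0\le t\le N$. By Lemma 7,
\begin{equation}\label{large}
HN\cdot\#\mathcal B\ll xH+xH^{1/2}N,\qquad\text{so that}\qquad\#\mathcal B\ll x^{1-c}.
\end{equation}
We discard $\mathcal B$, the integers $d<4H^2$ and the perfect $n$-th powers. For the remaining $d$, the required inequality holds for irreducible fractions with $q\ge H^{A_3}$. For $q<H^{A_3}$ it follows, with a large $A$, from Liouville's bound $|\sqrt[n]{d}-p/q|\gg x^{-1}q^{-n}$. The inequality for irreducible fractions implies it for all fractions. $\square$
\vspace{0.3cm}

\textsc{Proof of Theorem 2.} We use case (C) with $\delta=\varepsilon/2$, $H=x^{1/2}$ and $N=H^{c_3}$. To an integral polynomial $F(T)=b_3T^3+b_2T^2+b_1T+b_0$ with $|b_i|\le2x$ we attach the triple $\tau(F)$ given by
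\[
u=9b_1b_3-3b_2^2,\qquad v=9b_1b_2b_3-2b_2^3-27b_0b_3^2,\qquad z=27b_3^2 .
\]
With $X=3b_3T+b_2$ we have
\begin{equation}\label{reduce}
27b_3^2\,\bigl(F(T)-t\bigr)=X^3+uX-(v+tz).
\end{equation}

We claim that $\tau(F)$ is admissible for all but $O(x^{4-1/16})$ polynomials $F$. Discard those with $u=0$ or $|b_3|<x^{15/16}$. Since $u,z\ll x^2$ and $v\ll x^3$, the function $\Delta=-4u^3-27v^2$ varies by $O(x^{11/2})$ in $\mathcal D$. So the triple can fail to be admissible only if $\Delta(u,v)\ll x^{11/2}$. As a polynomial in $b_0$, the discriminant $\Delta$ is quadratic with leading coefficient $-27^3b_3^4$. Hence, for given $b_1,b_2,b_3$, this happens for $O(1+x^{11/4}b_3^{-2})=O(x^{7/8})$ values of $b_0$. This proves the claim.

Over $\mathbb C$, the map $F\mapsto\tau(F)$ takes all values with $z\ne0$. Hence $R(\tau(F))$ is a non-zero polynomial of bounded degree in the $b_i$ for each $R\in\mathcal E$. The number of $F$ for which one of these polynomials vanishes is $O(H^{1/2}x^3)$.

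Let $A'$ be a large constant. Call a cubic polynomial \emph{bad} if its coefficients lie in $[-x,x]$ and it has a real root $\alpha$ with $|\alpha-p/q|\le q^{-2-\varepsilon}$ for some irreducible fraction with $q\ge x^{A'}$. In that case the fraction $p'/q'=3b_3p/q+b_2$, written in lowest terms, satisfies
\[
H^{A_3}\le\frac q{3x}\le q'\le q,\qquad\Bigl|3b_3\alpha+b_2-\frac{p'}{q'}\Bigr|\le\frac{3x}{q^{2+\varepsilon}}\le\frac1{q'^{\,2+\delta}} .
\]
If $\tau(F)$ is admissible, the real roots of (\ref{reduce}) for $0\le t\le N$ lie on at most three real branches $\alpha(t)$. So Lemma 7 shows that, for all $F$ outside the two exceptional sets above, $F-t$ is bad for only $O(1)$ integers $t\in[0,N]$. Every bad polynomial has at least $N$ representations as $F-t$. Therefore the number of bad polynomials is $\ll x^4/N+x^{4-1/16}$.

Finally, fractions with $q<x^{A'}$ are covered by Liouville's bound $|\alpha-p/q|\gg x^{-3}q^{-3}$, which holds for the roots of irreducible polynomials. $\square$
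\vspace{0.5cm}

\textbf{\S 7. Proofs of Theorem 3 and of the corollaries.}
\vspace{0.5cm}

\textsc{Proof of Theorem 3.} We split the denominators into three ranges.

Let $Q_0\le q\le x^{1/5}$. For a given $q$ there are $O(qx^{1/n})$ relevant numerators. Each of them confines $d$ to an interval of length $O(x^{1-1/n}q^{-2-\varepsilon})$. So this range contributes
\[
\ll\sum_{Q_0\le q\le x^{1/5}}\bigl(xq^{-1-\varepsilon}+qx^{1/n}\bigr)\ll xQ_0^{-\varepsilon}+x^{9/10}.
\]

By (\ref{large}), the range $q\ge x^{A_3/4}$ contributes $O(x^{1-c})$.

It remains to treat $x^{1/5}<q<x^{A_3/4}$. By (\ref{window}), it suffices to count, for $O(1)$ values of $Q\ge x^{1/5}$, the set $\mathcal B_Q$ of those $d\le x$ for which the system
\[
1\le q\le Q,\qquad|q\sqrt[n]{d}-p|\le Q^{-1-\varepsilon/2}
\]
is solvable. Here $Q$ is too small to apply Lemma 5 to $d$ itself, so we apply it to a small divisor of $d$.

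Take $A_1,c_1$ from Lemma 5 with $\delta=\varepsilon/2$, and put $V_0=(\ln x)^{1/c_1}$, $V_1=x^{1/(5A_1)}$. Let $V_0\le V\le V_1$, and consider the numbers $d=ab\in\mathcal B_Q$ with $V<a\le2V$. Fix $b\le x/V$, and put $\theta=\sqrt[n]{b}$ and $H=V/4$. Then $1\le\theta\le Q^5$ and $Q\ge H^{A_1}$, and every pair $(v,1)$ with $V<v\le2V$ is admissible. By Lemma 5, each interval $[v,v+H^{c_1}]$ contains $O(1)$ suitable values of $a$. Thus there are $O(V^{1-c_1})$ values of $a$ for each $b$, and $O(xV^{-c_1})$ numbers $d$ in all.

Summing over $V=2^jV_0$, we find that only $O(x/\ln x)$ elements of $\mathcal B_Q$ have a divisor in $(V_0,V_1]$. By the upper bound sieve \cite[Theorem 2.2]{HR}, the number of $d\le x$ with no prime divisor in this interval is $\ll x\ln V_0/\ln V_1\ll x\ln\ln x/\ln x$. $\square$
\vspace{0.3cm}

\textsc{Proof of Corollary 1.} We have $c_\varepsilon(\xi)<y$ exactly when $|\xi-p/q|<yq^{-2-\varepsilon}$ for some irreducible fraction. The fractions with $q<Q_0$ define a finite union of intervals modulo $1$. Since $\sqrt[n]{d}$ is uniformly distributed modulo $1$, the density of the corresponding $d$ equals the measure of this union.

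For large $Q_0$ and $q\ge Q_0$ we have $yq^{-2-\varepsilon}\le q^{-2-\varepsilon/2}$. So these fractions add a set of $\xi$ of measure $O(Q_0^{-\varepsilon/2})$. By Theorem 3, they add a set of $d$ of upper density $O(Q_0^{-\varepsilon/2})$. Letting $Q_0\to\infty$, we obtain the limit formula. The measure is at most $2y\sum_q\varphi(q)q^{-2-\varepsilon}=2y\,\zeta(1+\varepsilon)/\zeta(2+\varepsilon)$. The last assertion follows on letting $y\to0$, because $|\xi-p_j/q_j|\le1/(a_{j+1}q_j^2)$. $\square$
\vspace{0.3cm}

\textsc{Proof of Corollary 2.} Write $F(p,q)=b_3\prod_j(p-\alpha_jq)$. The roots $\alpha_j$ are at distance $\gg x^{-2}$ from one another, by Mahler's separation bound. So the two larger factors are $\gg x^{-2}q$, and the same holds for the smallest factor if its root is not real. If that root is real, the factor is at least $x^{-A}q^{-1-\varepsilon}$ by Theorem 2, where we may assume that $A\ge2$. $\square$

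\renewcommand{\refname}{\normalsize{References}}
\end{document}
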